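\documentclass[11pt]{amsart}

\usepackage{a4wide, amsmath, amsfonts, amssymb, amsthm, enumerate}
\usepackage{hyperref}

\allowdisplaybreaks[2]
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem*{property}{Property}

\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bS}{\mathbf{S}}
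\newcommand{\tbX}{\tilde{\mathbf{X}}}
\newcommand{\tY}{\tilde{Y}}
\newcommand{\tZ}{\tilde{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\osc}{osc}

\title[Reflected rough differential equations along price paths]{Reflected Rough Differential Equations\\ along Price Paths: A Sharp Uniqueness Criterion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A rough differential equation with reflection can have several solutions once its state space has dimension two. This has kept constrained dynamics, such as trading rules which react to a high-water mark, outside the rough path approach to robust finance. We prove that finite $\psi$-variation of the driving c\`adl\`ag rough path guarantees uniqueness if and only if $\int_0^1 \psi(x) x^{-3} \dd x = \infty$. The result covers convex polyhedra with normal reflection, orthants with Harrison--Reiman reflection and, for continuous geometric drivers, smooth domains with oblique reflection. The It\^o lift of every c\`adl\`ag (Young) semimartingale meets the criterion. Outside a single null set, all of these equations therefore have unique solutions. In the polyhedral cases we show that the solution is H\"older stable under rough path perturbations of the driver and is the limit of the natural discrete-time scheme.
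\end{abstract}

\maketitle

\section{Introduction}

In a model-free description of a financial market, the gains from trading should be determined by the realized price trajectory, and they should change little when this trajectory is perturbed. F\"ollmer's calculus \cite{Follmer} achieves the first aim for strategies of gradient type. Allan, Liu and Pr\"omel \cite{ALP}, building on Perkowski and Pr\"omel \cite{PP}, achieve both by means of Lyons' rough paths \cite{Lyons}. They show that a c\`adl\`ag path with Property (RIE) has a canonical rough path lift, that rough integrals against this lift are limits of gains from discrete trading, and that semimartingale paths have the property. Their strategies are prescribed functionals of the price path. Smooth feedback rules lead to rough differential equations, which Allan, Kwossek, Liu and Pr\"omel \cite{AKLP} treat under the same property.

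Many trading rules combine feedback with a constraint. Under a drawdown restriction the position depends on the running maximum of the investor's own wealth (Grossman and Zhou \cite{GZ}), and under transaction costs the portfolio is kept inside a no-trade region (Davis and Norman \cite{DN}). The state of such a system solves a reflected equation
\begin{equation}\label{eq:intro}
Y_t = y + \int_0^t f(Y_u) \dd \bX_u + K_t,
\end{equation}
where $K$ acts only on the boundary of a domain $\cD \subseteq \R^m$ and keeps $Y$ in $\cD$. Within It\^o's theory these equations are classical; see Tanaka \cite{Tanaka}, Lions and Sznitman \cite{LS} and Dupuis and Ishii \cite{DI}.

Within rough path theory they have been a persistent difficulty. Existence was proved by Aida \cite{Aida1,Aida2} and, with jumps, by Allan, Liu and Pr\"omel \cite{ALPrefl}. Uniqueness is known for drivers of finite $p$-variation with $p<2$ (Falkowski and S\l{}omi\'nski \cite{FS}, and \cite{ALPrefl}), and for $m=1$ (Deya, Gubinelli, Hofmanov\'a and Tindel \cite{DGHT}, and \cite{ALPrefl}). Gassiat \cite{Gassiat} then found a linear equation in a half-plane for which uniqueness fails among $p$-rough paths, for every $p>2$. For this one equation he also identified a sharp condition on the modulus of continuity of the driver, which Brownian motion just satisfies. The case that matters for finance thus lies between the positive and the negative results. To our knowledge it has remained open whether \eqref{eq:intro} has a unique solution for general $f$ and $m \geq 2$, even when $\bX$ is a Brownian rough path. Without uniqueness there is no solution map whose stability could be studied.

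We settle this question. Theorem~\ref{thm:main} states that finite $\psi$-variation of a c\`adl\`ag rough path forces uniqueness in \eqref{eq:intro} exactly when
\begin{equation}\label{eq:osgood}
\int_0^1 \frac{\psi(x)}{x^3} \dd x = \infty.
\end{equation}
The condition is deterministic and involves neither $f$ nor $\cD$. The theorem applies to all convex polyhedra with normal reflection and to orthants with Harrison--Reiman reflection \cite{HR}. For continuous geometric drivers it extends to smooth domains with oblique reflection (Corollary~\ref{cor:smooth}). A quantitative version is given in Theorem~\ref{thm:stability}. If the largest sum of $N$ squared increments of $\bX$ is $o(\log N)$, then the solution map is H\"older continuous at $\bX$, although nearby drivers may admit several solutions. With $O(\log N)$, uniqueness can fail.

The It\^o lift of every c\`adl\`ag semimartingale, and of every Young semimartingale, satisfies both conditions almost surely (Proposition~\ref{prop:semi}). The exceptional set does not depend on the equation, so the coefficients, the domain and the starting point may even be chosen with knowledge of the path. Strategies with high-water marks become admissible in the sense of \cite{ALP}, and their capital is a stable limit of the capital from discrete trading. Property (RIE) alone is not sufficient for uniqueness (Remark~\ref{rem:RIE}).

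The proof rests on an estimate for linear systems. The difference of two solutions obeys a linear rough equation which is interrupted, at times over which we have no control, by partial projections. We show that this system grows at most exponentially in the squared $2$-variation of the driver along a partition, whatever the projections are (Lemma~\ref{lem:product}). Along a partition with $N$ points, the discretization error is a negative power of $N$. Comparing the two quantities gives the criterion.

Several ideas come from earlier work. Proving uniqueness by discretization, with a scale-by-scale argument in the borderline case, goes back to Davie \cite{Davie}; see also Friz and Victoir \cite[Chapter~10]{FV}. The link between Skorokhod maps and matrix products of bounded variation is due to Krej\v{c}\'i and Vladimirov \cite{KV}, and the norms we use are those of Vladimirov, Elsner and Beyn \cite{VEB}. Our counterexample is Gassiat's, with a particular choice of parameters. We do not treat convex domains which are neither smooth nor polyhedral, nor do we verify the criterion for typical price paths in the game-theoretic sense.

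\medskip

\noindent\textbf{Organization of the paper:} Section~\ref{sec:setting} describes the class of reflections and constructs solutions. Section~\ref{sec:unique} contains the uniqueness criterion and the stability estimate. Section~\ref{sec:finance} applies them to semimartingales and to trading with feedback.

\section{Reflected equations driven by c\`adl\`ag rough paths}\label{sec:setting}

After fixing notation, we isolate in Section~\ref{subsec:PC} the property of a reflection on which our arguments depend. Section~\ref{subsec:existence} collects the facts which hold for every rough path.

\subsection{Basic notation}

Fix $T>0$ and $p \in (2,3)$. For a path $A$ we write $A_{s,t} = A_t - A_s$. For a path or a two-parameter function, $\|A\|_{q,I}$ is the $q$-variation on an interval $I$, which may be half-open, and $\osc_I A = \sup_{s,t \in I}|A_{s,t}|$. We omit $I$ when it is $[0,T]$. A \emph{control} is a nondecreasing c\`adl\`ag path $W$. If $A$ is right-continuous and has finite $q$-variation, then $|A_{s,t}|^q \leq W_{s,t}$, where $W$ is the right-continuous version of $t \mapsto \|A\|^q_{q,[0,t]}$.

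A \emph{$p$-rough path} $\bX = (X,\X)$ over $\R^d$ consists of c\`adl\`ag maps $X$ and $\X$, with values in $\R^d$ and $\R^{d \times d}$, which satisfy Chen's relation
\[
\X_{s,t} = \X_{s,u} + \X_{u,t} + X_{s,u} \otimes X_{u,t},
\]
and for which $|\bX_{s,t}| := |X_{s,t}| + |\X_{s,t}|^{1/2}$ has finite $p$-variation $\|\bX\|_p$. We use the uniform distance
\[
\rho(\bX,\tbX) := \sup_{s \leq t} \big(|X_{s,t} - \tilde X_{s,t}| + |\X_{s,t} - \tilde\X_{s,t}|\big).
\]
A c\`adl\`ag pair $(F,F')$ is \emph{controlled} by $X$ if $\|F'\|_p < \infty$ and the remainder $R^F_{s,t} := F_{s,t} - F'_s X_{s,t}$ has finite $p/2$-variation. Its rough integral satisfies, by Friz and Zhang \cite[Section~2]{FZ},
\begin{equation}\label{eq:rough}
\bigg|\int_s^t F_u \dd\bX_u - F_s X_{s,t} - F'_s \X_{s,t}\bigg| \leq C\big(\|R^F\|_{\frac p2,[s,t)} \|X\|_{p,[s,t]} + \|F'\|_{p,[s,t)} \|\X\|_{\frac p2,[s,t]}\big).
\end{equation}
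In particular, the jump of the integral at $t$ is $F_{t-}X_{t-,t} + F'_{t-}\X_{t-,t}$.

Given numbers $\Omega_0, \Omega_1, \ldots \geq 0$, we write $\Omega(a,b) = \sum_{a \leq k < b} \Omega_k$. Young's argument of removing partition points one at a time gives the following standard lemma.

\begin{lemma}\label{lem:young}
Let $\theta > 1$. If $\Xi_{a,a+1} = 0$ and $|\Xi_{a,c} - \Xi_{a,b} - \Xi_{b,c}| \leq \Omega(a,c)^\theta$ for all integers $a<b<c$ in some range, then $|\Xi_{a,b}| \leq C_\theta\, \Omega(a,b)^\theta$ in that range.
\end{lemma}

Unless stated otherwise, the constants denoted by $C$ or implied by $O(\cdot)$ in Sections~\ref{sec:setting} and~\ref{sec:unique} depend only on $p$, the vector field $f$ and the projection $\Pi$ introduced below.

\subsection{Skorokhod maps and Property (PC)}\label{subsec:PC}

Let $\cD \subseteq \R^m$ be closed, and let $\Pi \colon \R^m \to \cD$ be a map which fixes the points of $\cD$. Let $z$ be a step path which starts in $\cD$ and is constant between the times $0 = u_0 < \cdots < u_n = T$. The constrained step path $\Gamma(z)$ is defined by
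\begin{equation}\label{eq:Gamma}
\Gamma(z)_0 = z_0, \qquad \Gamma(z)_{u_{i+1}} = \Pi\big(\Gamma(z)_{u_i} + z_{u_i,u_{i+1}}\big).
\end{equation}

\begin{property}[\textbf{PC}]
The map $\Pi$ satisfies the following two conditions.
\begin{enumerate}[(i)]
\item There are norms $\|\cdot\|_L$ and $\|\cdot\|_R$ on $\R^m$ such that, for all $a,b \in \R^m$, we have $\Pi(a) - \Pi(b) = \Theta(a-b)$ for some matrix $\Theta$ with
\begin{equation}\label{eq:para}
\|\Theta x\|_L + |x - \Theta x| \leq \|x\|_L, \qquad \|\Theta^\top x\|_R + |x - \Theta^\top x| \leq \|x\|_R, \qquad x \in \R^m.
\end{equation}
\item There are $\epsilon_0, c > 0$ such that $\|\Gamma(z) - z\|_1 \leq c \osc z$ for every step path with $\osc z \leq \epsilon_0$.
\end{enumerate}
\end{property}

The letters stand for ``paracontracting'', the term used for such matrices in \cite{VEB}. Let $\cT$ be the set of all matrices satisfying \eqref{eq:para}. It is compact, convex and closed under products. For a sequence $\Theta_0, \Theta_1, \ldots \in \cT$ put
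\[
U(j,i) := \Theta_{j-1} \cdots \Theta_i \quad \text{for } i<j, \qquad U(i,i) := I.
\]
These matrices have operator norm at most $1$ with respect to $\|\cdot\|_L$. Summing \eqref{eq:para} along the sequence shows that $U$ has bounded variation in each variable:
\begin{equation}\label{eq:BV}
\sum_{j \geq i} |U(j+1,i) - U(j,i)| \leq C, \qquad \sum_{i < j} |U(j,i+1) - U(j,i)| \leq C.
\end{equation}

For two step paths $z$ and $\tilde z$, condition (i) provides matrices $\Theta_i \in \cT$ with
\begin{equation}\label{eq:linear}
\big(\Gamma(z) - \Gamma(\tilde z)\big)_{u_j} = U(j,0)(z_0 - \tilde z_0) + \sum_{i<j} U(j,i)(z - \tilde z)_{u_i,u_{i+1}}.
\end{equation}
Summation by parts and \eqref{eq:BV} give
\begin{equation}\label{eq:lip}
\|\Gamma(z) - \Gamma(\tilde z)\|_\infty \leq C\|z - \tilde z\|_\infty.
\end{equation}
Hence $\Gamma$ extends by continuity to all c\`adl\`ag paths starting in $\cD$, and \eqref{eq:lip} and (ii) remain valid. The extension is non-anticipating, it can be restarted from its value at any time, and it satisfies $\Gamma(z)_t = \Pi(\Gamma(z)_{t-} + z_{t-,t})$. Comparison with a constant path gives $\osc_I \Gamma(z) \leq C \osc_I z$, using only (i).

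\begin{proposition}\label{prop:examples}
Property \textup{(PC)} holds in the following cases.
\begin{enumerate}[(a)]
\item $\Pi$ is the nearest point projection onto a convex polyhedron with non-empty interior.
\item $\cD = \R^m_+$ and $\Pi(a) = a + (I-Q)\kappa$, where $\kappa$ is the solution of $\kappa = (Q\kappa - a)^+$, and $Q$ has nonnegative entries, zero diagonal and spectral radius less than $1$.
\end{enumerate}
It is preserved under Cartesian products and invertible linear changes of coordinates.
\end{proposition}

In (a) and (b), $\Gamma$ is the classical Skorokhod map of \cite{Tanaka,HR,DI}, since both maps are continuous and they agree on step paths.

\begin{proof}
The last assertion is immediate.

\textit{Case (a).} We first show that, for a finite family of orthogonal projections $P_1,\ldots,P_r$, all sequences $x_{k+1} = P_{i_k}x_k$ satisfy
\begin{equation}\label{eq:proj}
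|x_n - x_0|^2 \leq C\big(|x_0|^2 - |x_n|^2\big), \qquad \sum_k |x_{k+1} - x_k| \leq C|x_0|.
\end{equation}
This is known (see G\"unt\"urk and Thao \cite{GT} and the references there), and follows by induction on $r$. We may suppose that $x_0$ is orthogonal to the intersection $F$ of the ranges. The induction hypothesis applies until the first time $n$ at which every projection has been used. Since $|x_n - x_{n-1}|^2 = |x_{n-1}|^2 - |x_n|^2$, the points $x_1,\ldots,x_n$ lie within distance $C(|x_0|^2 - |x_n|^2)^{1/2}$ of $x_0$. Each range contains one of them, and $\max_i |x - P_i x|$ is a norm on $F^\perp$. Thus $|x_n| \leq \lambda |x_0|$ for a constant $\lambda<1$. This gives the first inequality at all later times. The second follows by cutting the sequence into such stretches and summing a geometric series.

The space $\R^m$ is covered by finitely many polyhedra, on each of which $\Pi$ is the orthogonal projection onto the affine hull of a face. Hence $\Pi(a) - \Pi(b) = \Theta(a-b)$, where $\Theta$ is a convex combination of finitely many fixed orthogonal projections $P_i$. By \eqref{eq:proj},
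\[
\|x\|_L := \|x\|_R := |x| + \sup \sum_k |x_{k+1} - x_k|
\]
is a norm, the supremum being over all sequences as above with $x_0 = x$. Each $P_i = P_i^\top$ satisfies \eqref{eq:para} for this norm, and (i) follows.

Write $\cD = \{y : n_i \cdot y \geq c_i \text{ for all } i\}$, and let $A$ be the set of constraints which are active somewhere along $\Gamma(z)$. The function $\max_{i \in A}(n_i \cdot y - c_i)$ attains its minimum on $\cD$, and this minimum is at most $C\osc z$. There are finitely many possible sets $A$, so the minimum is zero if $\osc z$ is small enough. If $v$ is the vector from a minimizer to an interior point of $\cD$, then $v \cdot n_i > 0$ for all $i \in A$. We fix one such $v$ for each $A$. The increments of $K = \Gamma(z) - z$ lie in the cone spanned by $(n_i)_{i \in A}$, so $\|K\|_1 \leq C\, v \cdot K_{0,T} \leq C\osc z$.

\textit{Case (b).} Let $H = I - Q$ and $\Pi_i(a) = a + (a^i)^- He_i$. Applying $\Pi_1,\ldots,\Pi_m$ cyclically is the Gauss--Seidel iteration for the monotone contraction $\kappa \mapsto (Q\kappa - a)^+$, so it converges to $\Pi$. The increments of $\Pi_i$ are given by convex combinations of $I$ and $P_i = I - He_ie_i^\top$. It therefore suffices to check \eqref{eq:para} for the $P_i$.

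The solution of $H^\top v = (1,\ldots,1)^\top$ has positive entries, and the norm $\|x\| = \sum_j v^j|x^j|$ satisfies $\|P_i x\| \leq \|x\| - |x^i|$. A multiple of it serves as $\|\cdot\|_L$. Since $H^\top P_i^\top = (I - H^\top e_ie_i^\top)H^\top$, the same construction for $H^\top$, composed with $H^\top$, gives $\|\cdot\|_R$. Condition (ii) follows as in (a), because $v \cdot He_i = 1$ for all $i$.
\end{proof}

\subsection{Existence and compactness}\label{subsec:existence}

From now on $\Pi$ has Property (PC), and $f \colon \R^m \to \mathcal{L}(\R^d;\R^m)$ is of class $C^3_b$. We write $f_2 = \D f\, f$. A drift is included by taking time as a component of $X$.

\begin{definition}\label{def:solution}
A c\`adl\`ag path $Y$ is a \emph{solution} of \eqref{eq:intro}, started at $y \in \cD$, if $R^Y_{s,t} := Y_{s,t} - f(Y_s)X_{s,t}$ has finite $p/2$-variation and
\[
Y = \Gamma(Z), \qquad Z := y + \int_0^\cdot f(Y_u) \dd\bX_u,
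\]
where the integral is that of the controlled path $(f(Y),f_2(Y))$. We put $K := Y - Z$.
\end{definition}

The jumps of a solution are given by
\begin{equation}\label{eq:jump}
Y_t = \Pi\big(Y_{t-} + f(Y_{t-})X_{t-,t} + f_2(Y_{t-})\X_{t-,t}\big).
\end{equation}
The next two results follow the lines of \cite{Aida1,ALPrefl}. We prove them because our class of reflections is different.

\begin{lemma}\label{lem:apriori}
There is $\omega_0>0$ such that every solution satisfies
\[
\|Y\|_{p,[s,t]} + \|R^Y\|_{\frac p2,[s,t]} \leq C\|\bX\|_{p,[s,t]} \qquad \text{whenever} \quad \|\bX\|_{p,[s,t]} \leq \omega_0.
\]
Moreover, $\|Y\|_p + \|R^Y\|_{p/2}$ is bounded in terms of $p$, $f$, $\Pi$ and an upper bound for $\|\bX\|_p$.
\end{lemma}

\begin{proof}
Let $\omega = \|\bX\|_{p,[s,t]} \leq \omega_0 \leq 1$ and $r = \|R^Y\|_{p/2,[s,t]}$, so that $\|Y\|_{p,[s,t]} \leq C(\omega + r)$. Comparing $f(Y_v)$ with $f(Y_u + f(Y_u)X_{u,v})$ gives
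\begin{equation}\label{eq:RfY}
|R^{f(Y)}_{u,v}| \leq C\big(|R^Y_{u,v}| + |X_{u,v}|^2\big).
\end{equation}
By \eqref{eq:rough}, the function $Z_{u,v} - f(Y_u)X_{u,v}$ has $p/2$-variation at most $C\omega(\omega + r)$ on $[s,t]$. In particular $\osc_{[s,t]} Z \leq C\omega(1+r)$.

Suppose that $\osc_{[s,t]} Z \leq \epsilon_0$. Then (PC)(ii) gives $\|K\|_{1,[s,t]} \leq C\omega(1+r)$, and so $r \leq C\omega(1+r)$. For small $\omega_0$ we conclude that $r \leq C\omega$ and $\osc_{[s,t]} Z < \epsilon_0/2$. To remove the supposition, note that the jumps of $Z$ on $(s,t]$ are smaller than $\epsilon_0/2$ if $\omega_0$ is small. The argument thus applies up to the first time at which the oscillation exceeds $\epsilon_0/2$, and it shows that there is no such time.

For the last assertion, divide $[0,T)$ into at most $1 + (\|\bX\|_p/\omega_0)^p$ half-open intervals on which the first assertion applies, and bound the jumps at their endpoints by \eqref{eq:jump}.
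\end{proof}

\begin{proposition}\label{prop:existence}
Let $\bX$ be a $p$-rough path and let $y \in \cD$.
\begin{enumerate}[(i)]
\item Let $Y^n$ be solutions driven by $\bX^n$, where $\sup_n\|\bX^n\|_p < \infty$, $\rho(\bX^n,\bX) \to 0$ and $Y^n_0 \to y$. Then a subsequence of $(Y^n)$ converges uniformly to a solution driven by $\bX$.
\item There exists a solution driven by $\bX$ and started at $y$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Fix $p' \in (p,3)$. By interpolation, $\bX^n \to \bX$ in $p'$-variation. Given a small $\epsilon>0$, divide $[0,T)$ into finitely many half-open intervals on which $\bX$ has $p'$-variation at most $\epsilon$. By Lemma~\ref{lem:apriori}, applied with $p'$, the oscillation of $Y^n$ on each of them is at most $C\epsilon$ for large $n$. The $Y^n$ are also uniformly bounded, so a subsequence converges uniformly to some $Y$.

By Lemma~\ref{lem:apriori} and lower semicontinuity, $\|R^Y\|_{p/2} < \infty$. By interpolation, $(f(Y^n),f_2(Y^n))$ converges in the controlled path norms of exponent $p'$. The rough integrals then converge uniformly by \cite[Proposition~2.7]{ALP}, and \eqref{eq:lip} gives $Y = \Gamma(Z)$.

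(ii) Take nested partitions with vanishing mesh which exhaust the jump times of $\bX$. Put $\bX^n_{s,t} = \bX_{\underline s,\underline t}$, where $\underline s$ is the last point of the $n$th partition in $[0,s]$. Then $\|\bX^n\|_p \leq \|\bX\|_p$, and $\rho(\bX^n,\bX) \to 0$ by \cite[Proposition~2.13]{ALP}. The equation driven by $\bX^n$ is the finite recursion \eqref{eq:jump}, so it has a solution, and (i) applies.
\end{proof}

\section{Uniqueness and stability}\label{sec:unique}

We first bound a product of matrices, then apply this bound to the difference of two solutions, and finally deduce the main results. The relevant size of the driver is
\[
\Lambda_N(\bX;I) := \sup \sum_{i=1}^N |\bX_{s_i,t_i}|^2,
\]
where the supremum is over all families of $N$ non-overlapping intervals $[s_i,t_i] \subseteq I$.

\subsection{A bound for interrupted linear systems}

Let $0 = i_0 < i_1 < \cdots < i_N = n$ be integers, and call $I_k = \{i_k,\ldots,i_{k+1}-1\}$ the $k$th \emph{block}. We write $\lfloor i \rfloor$ for the first element of the block containing $i$, and $i \prec j$ if $i$ lies in an earlier block than $j$. Given $\Omega_0,\ldots,\Omega_{N-1} \geq 0$ and an interval of integers $J$, let $\Omega(J)$ be the sum of the $\Omega_k$ over the blocks which meet $J$.

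\begin{lemma}\label{lem:product}
Let $\Theta_0,\ldots,\Theta_{n-1} \in \cT$, and let $g_0,\ldots,g_{n-1}$ be $m \times m$ matrices. Suppose that
\begin{equation}\label{eq:ghyp}
\bigg|\sum_{i \in J} g_i\bigg| \leq c\,\Omega(J)^{\frac12}, \qquad \bigg|\sum_{i,j \in J,\ i \prec j} g_i \otimes g_j\bigg| \leq c\,\Omega(J)
\end{equation}
for every interval $J$ which has $\Omega(J) \leq 1$ or lies in a single block. Put
\begin{equation}\label{eq:Phi}
\Phi_k := U(i_{k+1},i_k) + \sum_{i \in I_k} U(i_{k+1},i)\, g_i, \qquad \Phi(b,a) := \Phi_{b-1} \cdots \Phi_a.
\end{equation}
Then $|\Phi(b,a)| \leq C e^{C\Omega(a,b)}$ for all $a \leq b$, where $C$ depends only on $c$ and $\cT$.
\end{lemma}

\begin{proof}
\textit{Step 1: the first-order term.} Suppose that $\Omega := \Omega(a,b) \leq 1$, and expand $\Phi(b,a)$ in powers of $g$. The terms of degree zero, one and two are $U_0(b,a) = U(i_b,i_a)$ and
\begin{align*}
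U_1(b,a) &= \sum_i U(i_b,i)\, g_i\, U(\lfloor i \rfloor,i_a),\\
U_2(b,a) &= \sum_{i \prec j} U(i_b,j)\, g_j\, U(\lfloor j \rfloor,i)\, g_i\, U(\lfloor i \rfloor,i_a),
\end{align*}
where all indices range over $[i_a,i_b)$. By \eqref{eq:BV}, we can write
\[
U(i_b,i) = \sum_{h' \geq i} \alpha_{h'}, \qquad U(\lfloor i \rfloor,i_a) = \sum_{h \leq i} \beta_h, \qquad \sum_h \big(|\alpha_h| + |\beta_h|\big) \leq C.
\]
Then $U_1 = \sum_{h \leq h'} \alpha_{h'} (\sum_{h \leq i \leq h'} g_i) \beta_h$, so that $|U_1(b,a)| \leq C\Omega^{1/2}$. This bound also holds for a single block, whatever the size of $\Omega$.

\textit{Step 2: the second-order term.} In the same way, $U_2 = \sum_{h \leq h'} \alpha_{h'} S([h,h']) \beta_h$, where
\[
S(J) := \sum_{i,j \in J,\ i \prec j} g_j\, \kappa(i,j)\, g_i, \qquad \kappa(i,j) := U(\lfloor j \rfloor,i).
\]
Fix $J$, and redefine $\kappa(i,j)$ as zero if $i \notin J$ or $j \notin J$. For $i \prec j$ in $J$, let
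\[
\mu(i,j) := \kappa(i,j) - \kappa(i-1,j) - \kappa(i,j+1) + \kappa(i-1,j+1).
\]
Then $\kappa(i,j)$ is the sum of $\mu(i',j')$ over all $i',j' \in J$ with $i' \leq i$ and $j' \geq j$. Exchanging the sums and using \eqref{eq:ghyp}, we obtain
\begin{equation}\label{eq:S}
|S(J)| = \bigg|\sum_{i' \prec j'}\ \sum_{i' \leq i \prec j \leq j'} g_j\, \mu(i',j')\, g_i\bigg| \leq C\sum_{i' \prec j'} |\mu(i',j')|\, \Omega([i',j']).
\end{equation}

Fix $k$. For $i < i_k \leq j$ in $J$ we have $\kappa(i,j) = U(\lfloor j \rfloor,i_k)\,U(i_k,i)$. Thus $\mu(i,j)$ is the product of an increment of the first factor in $j$ and an increment of the second factor in $i$, each factor being set to zero outside $J$. By \eqref{eq:BV},
\[
\sum_{i < i_k \leq j} |\mu(i,j)| \leq C.
\]
If $i' \prec j'$ and $[i',j']$ meets $I_k$, then $i' < i_k \leq j'$ or $i' < i_{k+1} \leq j'$. Each $\Omega_k$ therefore appears in \eqref{eq:S} with a bounded coefficient. This proves $|S(J)| \leq C\Omega(J)$, and hence $|U_2(b,a)| \leq C\Omega$.

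\textit{Step 3: the remaining terms.} Let $\|\cdot\|$ be the operator norm for $\|\cdot\|_L$, so that $\|U_0\| \leq 1$. Put $\Xi = U_0 + U_1 + U_2$ and $E = \Phi - \Xi$. We claim that, for suitable constants $A$ and $\omega \leq 1/A$,
\begin{equation}\label{eq:E}
\|E(b,a)\| \leq A\,\Omega(a,b)^{\frac32} \qquad \text{whenever} \quad \Omega(a,b) \leq \omega.
\end{equation}
We use induction on $b-a$, noting that $E(b,a) = 0$ if $b - a \leq 1$. Choose $k \in [a,b)$ such that $\Omega(a,k)$ and $\Omega(k+1,b)$ are both at most $\Omega/2$. We have
\[
E(b,a) = E(b,k+1)\Phi_k\Phi(k,a) + \Xi(b,k+1)\Phi_k E(k,a) + \big(\Xi(b,k+1)\Phi_k\Xi(k,a) - \Xi(b,a)\big).
\]
The last bracket contains only terms of degree at least three, so by Steps 1 and 2 its norm is at most $C_1\Omega^{3/2}$. By the induction hypothesis and $A\omega \leq 1$, the matrices $\Phi_k$, $\Phi(k,a)$ and $\Xi(b,k+1)$ have norm at most $1 + C_2\omega^{1/2}$. Neither $C_1$ nor $C_2$ depends on $A$. Hence
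\[
\|E(b,a)\| \leq \big(2^{-\frac12}(1 + C_2\omega^{\frac12})^2 A + C_1\big)\Omega^{\frac32}.
\]
Take $A = 5C_1 + 1$, and then $\omega \leq 1/A$ so small that $2^{-1/2}(1 + C_2\omega^{1/2})^2 \leq 4/5$. This proves \eqref{eq:E}, and shows that $\|\Phi(b,a)\| \leq 2$ if $\Omega(a,b) \leq \omega$.

A general range of blocks splits into ranges of this kind, separated by at most $\Omega(a,b)/\omega$ single blocks. For a single block, $\|\Phi_k\| \leq 1 + C\Omega_k^{1/2} \leq Ce^{\Omega_k}$. Multiplying these bounds gives the result.
\end{proof}

\subsection{Comparison of two solutions}

\begin{proposition}\label{prop:comparison}
There is a constant $C_0$, depending only on $p$, $f$ and $\Pi$, with the following property. Let $Y$ and $\tY$ be solutions on $[s,t]$, driven by $\bX$ and $\tbX$ respectively, and put $\rho = \rho(\bX,\tbX)$. Let $W$ be a control such that
\begin{equation}\label{eq:W}
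|\bX_{u,v}|^p + |Y_{u,v}|^p + |R^Y_{u,v}|^{\frac p2} \leq W_{u,v},
\end{equation}
and such that the same bound holds for $\tbX$ and $\tY$. Then, for every $N \in \N$ with $N\rho \leq 1$,
\[
\sup_{[s,t]} |Y - \tY| \leq \exp\Big(C_0\big(1 + W_{s,t} + \Lambda_N(\bX;[s,t])\big)\Big) \Big(|Y_s - \tY_s| + N^{1-\frac3p} + N\rho\Big).
\]
\end{proposition}

\begin{proof}
\textit{Step 1: local expansions.} The passage times of $W$ give a partition $s = t_0 < t_1 < \cdots$ of $[s,t]$ into at most $N$ intervals with $W_{t_k,t_{k+1}-} \leq W_{s,t}/N$. By \eqref{eq:rough} and \eqref{eq:RfY}, for $u \in [t_k,t_{k+1}]$,
\[
\big|Z_{t_k,u} - f(Y_{t_k})X_{t_k,u} - f_2(Y_{t_k})\X_{t_k,u}\big| \leq Ce_k, \qquad e_k := W_{t_k,t_{k+1}-}^{1/p}\, W_{t_k,t_{k+1}}^{2/p},
\]
and likewise for $\tZ$. Since $1/p = (3/p - 1) + (1 - 2/p)$, we have
\begin{equation}\label{eq:ek}
\sum_k e_k \leq W_{s,t}^{3/p} N^{1-\frac3p}.
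\end{equation}

Put $\xi_k = Y_{t_k} - \tY_{t_k}$, and let $o_k$ be the supremum of $|\bX_{u,v}|^2$ over $[u,v] \subseteq [t_k,t_{k+1}]$. Define a linear map $B_k$ from $\R^d$ to the $m \times m$ matrices by
\[
B_k x := \int_0^1 \D\big(f(\cdot)x\big)(\tY_{t_k} + \lambda\xi_k) \dd\lambda,
\]
so that $(f(Y_{t_k}) - f(\tY_{t_k}))x = (B_k x)\xi_k$. Subtracting the two expansions gives
\begin{equation}\label{eq:expansion}
(Z - \tZ)_{t_k,u} = (B_k X_{t_k,u})\xi_k + O\big(o_k|\xi_k| + e_k + \rho\big), \qquad u \in [t_k,t_{k+1}].
\end{equation}

\textit{Step 2: a linear recursion.} Let $\tau>0$. Choose a refinement $(u_i)$ of the partition along which the step approximations of $Z$ and $\tZ$ have uniform error at most $\tau$. Write $t_k = u_{i_k}$; this defines the blocks $I_k$. Restart both solutions at $t_k$, replace the inputs by their step approximations, and apply \eqref{eq:lip} and \eqref{eq:linear}. We obtain matrices $\Theta_i \in \cT$, $i \in I_k$, with
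\[
\xi_{k+1} = U(i_{k+1},i_k)\xi_k + \sum_{i \in I_k} U(i_{k+1},i)(Z - \tZ)_{u_i,u_{i+1}} + O(\tau).
\]
Put $g_i = B_k X_{u_i,u_{i+1}}$ for $i \in I_k$, and define $\Phi_k$ by \eqref{eq:Phi}. Insert \eqref{eq:expansion}, and sum its error term by parts using \eqref{eq:BV}. The result is
\begin{equation}\label{eq:recursion}
\xi_{k+1} = \Phi_k\xi_k + O\big(o_k|\xi_k| + e_k + \rho + \tau\big).
\end{equation}

\textit{Step 3: verification of \eqref{eq:ghyp}.} Let $v_k$ be the maximum of $\sum|\bX_{u,v}|^2$ over the partitions of $[t_0,t_k]$ made of points $t_l$. Then $|\bX_{t_a,t_b}|^2 \leq v_b - v_a$. Set
\[
\Omega_k := o_k + (v_{k+1} - v_k) + W_{t_k,t_{k+1}} + \frac1N, \qquad \text{so that} \qquad \sum_k \Omega_k \leq 2\Lambda_N(\bX;[s,t]) + W_{s,t} + 1.
\]
In this step we abbreviate $X_{a,b} = X_{t_a,t_b}$, and put
\[
\hat\X_{a,b} := \sum_{a \leq k < l < b} X_{k,k+1} \otimes X_{l,l+1} = \X_{t_a,t_b} - \sum_{a \leq k < b} \X_{t_k,t_{k+1}}.
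\]
Consider a range of indices with $\Omega = \Omega(a,b) \leq 1$. We have $|X_{a,b}| \leq \Omega^{1/2}$ and $|\hat\X_{a,b}| \leq \Omega$. Since $\rho \leq 1/N \leq \Omega$, both $Y_{t_a,t_b} - f(Y_{t_a})X_{a,b}$ and $\tY_{t_a,t_b} - f(\tY_{t_a})X_{a,b}$ are $O(\Omega^{2/p})$. Now $B_k$ is a $C^2_b$ function of $(Y_{t_k},\tY_{t_k})$. Taylor's formula thus gives a bounded sequence $B'_k$ with
\[
B_b - B_a = B'_a X_{a,b} + O(\Omega^{\frac2p}), \qquad B'_b - B'_a = O(\Omega^{\frac1p}).
\]

Define
\[
G_{a,b} := \sum_{a \leq k < b} B_k X_{k,k+1}, \qquad \G_{a,b} := \sum_{a \leq k < l < b} G_{k,k+1} \otimes G_{l,l+1}.
\]
Apply Lemma~\ref{lem:young} to $G_{a,b} - B_a X_{a,b} - B'_a\hat\X_{a,b}$. Its additivity defect at $a<b<c$ is
\[
(B_b - B_a - B'_a X_{a,b})X_{b,c} + (B'_b - B'_a)\hat\X_{b,c} = O\big(\Omega(a,c)^{\frac2p + \frac12} + \Omega(a,c)^{\frac1p + 1}\big),
\]
and both exponents exceed $1$. Hence $G_{a,b} = B_a X_{a,b} + O(\Omega)$, which is $O(\Omega^{1/2})$. Next apply Lemma~\ref{lem:young} to $\G_{a,b} - B_a^{\otimes 2}\hat\X_{a,b}$. Its defect is
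\[
G_{a,b} \otimes G_{b,c} - B_a X_{a,b} \otimes B_a X_{b,c} + (B_b^{\otimes 2} - B_a^{\otimes 2})\hat\X_{b,c} = O\big(\Omega(a,c)^{1+\frac1p}\big).
\]
Hence $\G_{a,b} = O(\Omega)$.

This proves \eqref{eq:ghyp} when $J$ is a union of blocks. If $J \subseteq I_k$, the first sum in \eqref{eq:ghyp} is $O(o_k^{1/2})$ and the second is empty. A general $J$ is a union of blocks together with at most two parts of blocks. The additional terms in the double sum are products of the single sums over these three pieces, so \eqref{eq:ghyp} holds in all cases.

\textit{Step 4: conclusion.} By \eqref{eq:recursion} and Lemma~\ref{lem:product},
\[
|\xi_b| \leq Ce^{C\Omega(0,b)}|\xi_0| + C\sum_{k<b} e^{C\Omega(k+1,b)}\big(\Omega_k|\xi_k| + e_k + \rho + \tau\big).
\]
The constants do not depend on $\tau$, so we may let $\tau \to 0$. The discrete Gronwall inequality, applied to $e^{-C\Omega(0,b)}|\xi_b|$, gives
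\[
\max_b |\xi_b| \leq C\exp\Big(C\sum_k \Omega_k\Big)\Big(|\xi_0| + \sum_k e_k + N\rho\Big).
\]
On $[t_k,t_{k+1}]$ we have $|Y - \tY| \leq C((1+o_k)|\xi_k| + e_k + \rho)$, by \eqref{eq:lip} and \eqref{eq:expansion}. Use \eqref{eq:ek}, and absorb the factors $1 + o_k$ and $W_{s,t}^{3/p}$ into the exponential.
\end{proof}

\subsection{The uniqueness criterion}

A \emph{gauge} is a function $\psi \colon [0,\infty) \to [0,\infty)$ with $\psi(0) = 0$ such that $\psi(x)/x^2$ is positive and nondecreasing for $x>0$. A rough path has \emph{finite $\psi$-variation} if $\sum_{[u,v] \in \cP} \psi(|\bX_{u,v}|)$ is bounded over all partitions $\cP$ of $[0,T]$. The gauges $x^2$ and $x^2/\log(e + 1/x)$ satisfy \eqref{eq:osgood}. The gauge $x^2/\log^{1+\epsilon}(e + 1/x)$ does not, for any $\epsilon>0$.

We can now state our main result.

\begin{theorem}\label{thm:main}
Let $\psi$ be a gauge.
\begin{enumerate}[(i)]
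\item Suppose that \eqref{eq:osgood} holds, and let $\bX$ be a c\`adl\`ag $p$-rough path of finite $\psi$-variation. Then, for every $m$, every $\Pi$ with Property \textup{(PC)}, every $f \in C^3_b$ and every $y \in \cD$, equation \eqref{eq:intro} has exactly one solution $Y$. Moreover, solutions $Y^n$ as in Proposition~\ref{prop:existence}(i) converge uniformly to $Y$.
\item Suppose that \eqref{eq:osgood} fails. Then there is a continuous $p$-rough path of finite $\psi$-variation for which an equation with normal reflection in a half-plane has two solutions with the same starting point.
\end{enumerate}
\end{theorem}

\begin{proof}
(i) By Proposition~\ref{prop:existence}, only uniqueness needs proof. Let $Y \neq \tY$ be solutions started at $y$. Put $\xi = Y - \tY$ and $\sigma = \inf\{t : \xi_t \neq 0\}$, and fix a control $W$ satisfying \eqref{eq:W} for both solutions. By \eqref{eq:jump} there is $C_1 \geq 1$, depending also on $\bX$, with $|\xi_t| \leq C_1|\xi_{t-}|$ for all $t > 0$. In particular $\xi_\sigma = 0$. Set
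\[
L := (C_1 + 1)e^{4C_0}, \qquad \tau_k := \inf\{t : |\xi_t| \geq L^{-k}\}, \qquad N_k := \big\lceil L^{(k+1)p/(3-p)} \big\rceil.
\]
Then $\tau_k \downarrow \sigma$. For all large $k$ we have $L^{-k} \leq |\xi_{\tau_k}| \leq C_1L^{-k}$ and $W_{\sigma,\tau_k} \leq 1$. Proposition~\ref{prop:comparison}, applied on $J_k = [\tau_{k+1},\tau_k]$ with $\rho = 0$, gives
\[
L^{-k} \leq \exp\big(C_0(2 + \Lambda_{N_k}(\bX;J_k))\big)(C_1 + 1)L^{-k-1},
\]
that is, $\Lambda_{N_k}(\bX;J_k) \geq 2$.

Let $x_k = N_k^{-1/2}$ and $h(x) = \psi(x)/x^2$. Among $N_k$ increments, those of size at most $x_k$ contribute at most $1$ to the sum of squares. An increment of size $x > x_k$ satisfies $\psi(x) \geq h(x_k)x^2$. The supremum of the $\psi$-sums over $J_k$ is therefore at least $h(x_k)$. The intervals $J_k$ do not overlap, so $\sum_k h(x_k) < \infty$. As $h$ is nondecreasing and $x_k/x_{k+1}$ is bounded, this gives $\int_0^1 h(x)x^{-1} \dd x < \infty$, contradicting \eqref{eq:osgood}.

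(ii) We use the equation of \cite{Gassiat}. Let $T = 1$ and $\cD = \{y \in \R^2 : y^1 \geq 0\}$, and choose $f \in C^3_b$ with
\[
f(y)x = (y^2x^1 - x^2,\ y^1x^1) \qquad \text{for } |y| \leq 2,
\]
where superscripts denote coordinates. Define $\theta_n > 0$ by $\cosh\theta_n = 1 + 1/n$, so that $\theta_n = O(n^{-1/2})$. Let $X_0 = 0$. On $[\frac1{n+1},\frac1n]$ let $X$ consist of three linear pieces, along each of which one coordinate moves:
\begin{itemize}
\item $X^1$ rises from $0$ to $\theta_n$;
\item $X^2$ rises by $(\sinh\theta_n)/(n+1) = O(n^{-3/2})$;
\item $X^1$ returns to $0$.
\end{itemize}
Put $\X^{11}_{s,t} = \frac12(X^1_{s,t})^2$, and define the other entries by Stieltjes integration, which is possible since $X^2$ is continuous and nondecreasing. Then $|\bX_{s,t}| \leq Cn^{-1/2}$ for $s \leq t \leq 1/n$.

Group the intervals of any partition according to the linear piece $(a,b]$ which contains their right endpoint. In each group at most one interval starts before $a$. For a piece in $[\frac1{n+1},\frac1n]$, the sum of $|\bX_{s,t}|$ over its group is thus at most $Cn^{-1/2}$. Gauges are increasing and superadditive, so every $\psi$-sum is at most $3\sum_n \psi(Cn^{-1/2})$. This series converges because \eqref{eq:osgood} fails. The same grouping shows that
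\begin{equation}\label{eq:counter}
\|\bX\|_p < \infty \quad \text{for all } p>2, \qquad \Lambda_N(\bX;[0,1]) \leq C\sum_{n \leq N} \frac1n.
\end{equation}

The path $Y = 0$ is a solution, with $K = (X^2,0)$. For a second solution, let $Y_0 = 0$ and $Y_{1/n} = (0,1/n)$. On the three pieces of $[\frac1{n+1},\frac1n]$ it behaves as follows. On the first, $Y = (\sinh X^1,\cosh X^1)/(n+1)$. On the second, $Y^1$ falls to $0$ while $Y^2 = 1/n$. On the third, $Y$ stays at $(0,1/n)$ while $K^1$ rises by $\theta_n/n$. Both $Y$ and $K$ have finite variation, since $\sum_n \theta_n/n < \infty$. The sum of $|Y_s||X^1_{s,t}|$ over a group is $O(n^{-3/2})$, so $R^Y$ has finite $1$-variation. The equation holds in the Stieltjes sense on each $[1/n,1]$, and hence on $[0,1]$ by continuity.
\end{proof}

\begin{theorem}\label{thm:stability}
Let $\bX$ be a $p$-rough path with $\Lambda_N(\bX;[0,T]) = o(\log N)$ as $N \to \infty$. Then \eqref{eq:intro} has a unique solution $Y$ for each $y \in \cD$. For every $M>0$ and $\beta \in (0,1-p/3)$ there is a constant $C$, depending also on $\bX$, $M$ and $\beta$, such that
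\begin{equation}\label{eq:holder}
\|Y - \tY\|_\infty \leq C\big(|y - \tilde y| + \rho(\bX,\tbX)\big)^\beta.
\end{equation}
Here $\tY$ is any solution started at $\tilde y$ and driven by any $\tbX$ with $\|\tbX\|_p \leq M$ and $|y - \tilde y| + \rho(\bX,\tbX) \leq 1$. If $\tbX = \bX$, every $\beta<1$ is allowed. Uniqueness can fail if $o(\log N)$ is replaced by $O(\log N)$.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:apriori}, the control in Proposition~\ref{prop:comparison} can be chosen with $W_{0,T}$ bounded in terms of $M$ and $\|\bX\|_p$. With $\epsilon = |y - \tilde y| + \rho$, it follows that for every $\eta>0$,
\[
\|Y - \tY\|_\infty \leq C_\eta N^\eta\big(\epsilon + N^{1-\frac3p} + N\rho\big) \qquad \text{whenever} \quad N\rho \leq 1.
\]
If $\epsilon = 0$, let $N \to \infty$ to obtain uniqueness. Otherwise take $N = \lfloor\epsilon^{-p/3}\rfloor$ in general, and $N = \lceil\epsilon^{-p/(3-p)}\rceil$ if $\rho = 0$. The last assertion follows from \eqref{eq:counter}.
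\end{proof}

Uniqueness is a local matter, so curved boundaries can be treated by a change of coordinates.

\begin{corollary}\label{cor:smooth}
Let $\cD$ be the closure of a domain with smooth boundary, and let $\gamma$ be a smooth vector field which points strictly inwards on $\partial\cD$. Let $\bX$ be a continuous weakly geometric $p$-rough path with finite $\psi$-variation, for a gauge satisfying \eqref{eq:osgood}. Then there is at most one continuous $\cD$-valued path $Y$ with $\|R^Y\|_{p/2} < \infty$ and
\[
Y_t = y + \int_0^t f(Y_u) \dd\bX_u + \int_0^t \gamma(Y_u) \dd\ell_u,
\]
where $\ell$ is continuous, nondecreasing, and increases only when $Y \in \partial\cD$.
\end{corollary}

\begin{proof}
It suffices to show that two solutions which agree at a time $\sigma$ agree shortly afterwards. If $Y_\sigma$ is an interior point, apply Theorem~\ref{thm:main} with $\Pi$ the identity. Otherwise, the flow of $\gamma$ provides a chart $\chi$ near $Y_\sigma$ which maps $\cD$ to $\{y^1 \geq 0\}$ and satisfies $\D\chi\,\gamma = e_1$. Apply the chain rule for weakly geometric rough paths (Friz and Hairer \cite[Chapter~7]{FH}). For a short time, the images of both solutions solve the equation with normal reflection in the half-space and with vector field $(\D\chi\, f) \circ \chi^{-1}$. After a cut-off this field is in $C^3_b$, and Theorem~\ref{thm:main} applies.
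\end{proof}

\section{Semimartingales and trading with feedback}\label{sec:finance}

We now show that the usual price models lie on the good side of the criterion, and then connect the solutions with discrete trading and with It\^o's theory.

\subsection{Semimartingales satisfy the criterion}

We work on a filtered probability space satisfying the usual conditions. A \emph{Young semimartingale} is a process $X = M + A$, where $M$ is a c\`adl\`ag local martingale and $A$ is an adapted c\`adl\`ag process of locally finite $q$-variation for some $q \in [1,2)$. Semimartingales are the case $q=1$. The \emph{It\^o lift} of $X$ is $\X_{s,t} = \int_s^t X_{s,u-} \otimes \mathrm{d} X_u$, where the integrals involving $A$ are Young integrals. Let
\[
\psi_*(x) := x^2\log^{-\frac23}(e + 1/x).
\]
This gauge satisfies \eqref{eq:osgood}. It is not optimal: the exact gauge for Brownian motion has an iterated logarithm (Taylor \cite{Taylor}, and \cite[Chapter~13]{FV} for the lift). It suffices for our purpose, and it allows a short proof in the presence of jumps.

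\begin{proposition}\label{prop:semi}
Almost surely, the It\^o lift of a Young semimartingale has finite $\psi_*$-variation on $[0,T]$. In particular, $\Lambda_N(\bX;[0,T]) = O((\log N)^{2/3})$.
\end{proposition}

\begin{proof}
\textit{Step 1.} By moving the large jumps into $A$ and localizing, we may assume that $M$ is a square integrable martingale, constant after $T$. Let $\bM = (M,\M)$ be its It\^o lift, and let $[M]$ and $\langle M\rangle$ denote the traces of its two brackets. For $\epsilon \in (0,1]$, set
\[
\tau_0 := 0, \qquad \tau_{k+1} := \inf\{t > \tau_k : |\bM_{\tau_k,t}| \geq \epsilon\}.
\]
On $\{\tau_k < \infty\}$, consider the martingale $L_t = (\epsilon^{-1}M_{\tau_k,t},\epsilon^{-2}\M_{\tau_k,t})$, $t \geq \tau_k$, stopped at $\tau_{k+1}$. It satisfies $\langle L\rangle_t \leq 2\epsilon^{-2}\langle M\rangle_{\tau_k,t}$, and $|L_{\tau_{k+1}}| \geq 1/4$ if $\tau_{k+1} < \infty$. By Chebyshev's inequality,
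\[
\sum_{k \geq 0} \P(\tau_k < \infty) \leq 1 + 32\epsilon^{-2}\,\E\langle M\rangle_T.
\]
For $\eta \in (0,1]$, call $[\tau_k,\tau_{k+1}]$ \emph{fast} if $\tau_{k+1} < \infty$ and $\langle M\rangle_{\tau_k,\tau_{k+1}} \leq \eta\epsilon^2$. By Lenglart's inequality \cite{Lenglart}, this has conditional probability at most $C\eta$ given $\mathcal{F}_{\tau_k}$. The expected number of fast intervals is therefore at most $C\eta\epsilon^{-2}$, where $C$ now depends on $\E\langle M\rangle_T$.

\textit{Step 2.} Let $H = [M] + \langle M\rangle$, and suppose that $H_{s,t} \leq \eta\epsilon^2$. The jumps of $M$ in $(s,t]$ are then at most $\epsilon$, and $\M_{u-,u} = 0$ for all $u$. If $(s,t]$ contains at most one of the times $\tau_k$, Chen's relation gives $|\bM_{s,t}| \leq c\epsilon$ for a universal constant $c$. Otherwise $(s,t]$ contains a fast interval.

Take $\epsilon = 2^{-j}$ and $\eta = j^{-2/3}$ for $j \geq 1$, and let $F_j$ be the corresponding number of fast intervals. An interval with $c2^{-j} < |\bM_{s,t}| \leq c2^{1-j}$ satisfies $\psi_*(|\bM_{s,t}|) \leq C4^{-j}j^{-2/3}$. By the previous paragraph, either $\psi_*(|\bM_{s,t}|) \leq CH_{s,t}$, or the interval contains a fast interval of level $j$. For every partition, the intervals with $|\bM_{s,t}| \leq c$ thus contribute at most
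\[
CH_T + C\sum_{j \geq 1} 4^{-j}j^{-\frac23}F_j
\]
to the $\psi_*$-sum. This has finite expectation, since $\sum_j j^{-4/3} < \infty$. As $\bM$ is c\`adl\`ag, the number and the size of the remaining increments are bounded independently of the partition. Hence $\bM$ has finite $\psi_*$-variation, and so finite $p$-variation for all $p>2$.

\textit{Step 3.} Choose $p>2$ with $1/p + 1/q > 1$. By Young's inequality,
\[
|A_{s,t}|^2 + |\X_{s,t} - \M_{s,t}| \leq C\big(\|M\|_{p,[s,t]} + \|A\|_{q,[s,t]}\big)\|A\|_{q,[s,t]},
\]
and by H\"older's inequality the right-hand side has bounded sums over partitions. Since $\psi_*(a+b) \leq C\psi_*(a) + 4b^2$, the lift $\bX$ has finite $\psi_*$-variation. The bound on $\Lambda_N$ follows by treating increments below and above $N^{-1/2}$ separately.
\end{proof}

The Stratonovich lift of a continuous semimartingale differs from the It\^o lift by a term of finite variation. Corollary~\ref{cor:smooth} therefore applies to almost all of its sample paths.

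\subsection{Discrete trading and Property (RIE)}

Let $S$ be a c\`adl\`ag path, and let $\cP^n = \{t^n_k\}$ be nested partitions of $[0,T]$ with vanishing mesh. Let $S^n$ be the step path which agrees with $S$ on $\cP^n$, and let $\bS^n$ be its lift by iterated sums. Property (RIE) of \cite{ALP} requires that $S^n$ and the Riemann sums $\int S^n \otimes \mathrm{d} S$ converge uniformly. It also requires that $|S_{s,t}|^p$ and $|\mathbb{S}^n_{s,t}|^{p/2}$, the latter for $s,t \in \cP^n$, be bounded by a single superadditive function of $(s,t)$. The limit $\bS$ is a $p$-rough path by \cite[Lemma~2.12]{ALP}, and
\begin{equation}\label{eq:RIE}
\sup_n \|\bS^n\|_p < \infty, \qquad \rho(\bS^n,\bS) \to 0.
\end{equation}
By \eqref{eq:jump}, the solution driven by $\bS^n$ is the projected Euler scheme
\begin{equation}\label{eq:euler}
Y^n_{t^n_{k+1}} = \Pi\big(Y^n_{t^n_k} + f(Y^n_{t^n_k})S_{t^n_k,t^n_{k+1}}\big), \qquad Y^n_0 = y.
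\end{equation}

\begin{corollary}\label{cor:euler}
Let $S$ satisfy Property \textup{(RIE)}, and let $\bS$ have finite $\psi$-variation for a gauge satisfying \eqref{eq:osgood}. Then the scheme \eqref{eq:euler} converges uniformly to the unique solution $Y$ driven by $\bS$. For every $g \in C^2_b(\R^m;\R^d)$, the path $g(Y)$ is an admissible strategy on $[0,T]$ in the sense of \cite[Definition~3.2]{ALP}.
\end{corollary}

\begin{proof}
The convergence follows from \eqref{eq:RIE} and Theorem~\ref{thm:main}. Admissibility means that $g(Y)$ is controlled by $S$ and jumps only at points of $\bigcup_n \cP^n$. The first holds because $Y$ is controlled. The second holds because $Y$ is the uniform limit of the step paths $Y^n$.
\end{proof}

\begin{example}[High-water marks]
Let $\bar S$ and $\bar V$ be the componentwise running maxima of the prices $S$ and of the capital $V$. Consider the feedback rule
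\[
\phi_t = g(S_t,V_t,\bar S_t,\bar V_t), \qquad V_t = v + \int_0^t \phi_u \dd\bS_u,
\]
where $g \in C^3_b$. In terms of $Y = (S,V,\bar S - S,\bar V - V)$, this is equation \eqref{eq:intro} with normal reflection in $\R^{d+1} \times \R^{d+1}_+$ and with $f(Y)x = (x,\phi \cdot x,-x,-\phi \cdot x)$. The state space has dimension four even for a single asset. The scheme \eqref{eq:euler} describes an investor who observes the market and applies the rule only at the dates in $\cP^n$. Under the assumptions of Corollary~\ref{cor:euler}, the rule defines a unique admissible strategy, and the capital of this investor converges to $V$.
\end{example}

\begin{remark}\label{rem:RIE}
The variation assumption in Corollary~\ref{cor:euler} cannot be dropped, because the driver $\bX$ of Theorem~\ref{thm:main}(ii) is an \textup{(RIE)} lift. To see this, choose nested partitions with vanishing mesh such that the first interval of $\cP^n$ is $[0,1/n]$ and the sum of $|\X_{u,v}|$ over its other intervals is at most $2^{-n}$. For $s,t \in \cP^n$, the iterated sum over $[s,t]$ is $\X_{s,t} - \sum\X_{u,v}$, where $[u,v]$ runs over the intervals of $\cP^n$ in $[s,t]$. This gives the uniform convergence. The iterated sum is bounded by $2\|\bX\|^2_{p,[s,t]} + w(s,t)$, where $w(s,t)$ is the sum of $|\X_{u,v}|$ over all $n$ and all intervals of $\cP^n$ in $[s,t] \cap (0,1]$. The function $w$ is finite and superadditive, which gives the required bound.
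\end{remark}

\subsection{Path-by-path well-posedness and consistency with It\^o's theory}

\begin{theorem}\label{thm:semi}
Let $X$ be a c\`adl\`ag semimartingale or Young semimartingale, with It\^o lift $\bX$. There is an event of probability one on which the following statements hold simultaneously for all $m$, all $\Pi$ with Property \textup{(PC)}, all $f \in C^3_b$ and all $y \in \cD$.
\begin{enumerate}[(i)]
\item Equation \eqref{eq:intro} has exactly one solution $Y$.
\item The stability estimate \eqref{eq:holder} holds for every $p \in (2,3)$ and $\beta \in (0,1-p/3)$.
\item The scheme \eqref{eq:euler}, along the stopping time partitions of \cite[Section~4]{ALP}, converges uniformly to $Y$.
\end{enumerate}
If $X$ is a semimartingale and $\Pi$, $f$ and $y$ are deterministic, then $Y$ is almost surely the solution of the reflected It\^o equation $Y = \Gamma(y + \int_0^\cdot f(Y_{u-}) \dd X_u)$.
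\end{theorem}

\begin{proof}
By \cite[Propositions~4.1 and~4.4]{ALP} and their proofs, almost every path of $X$ satisfies Property (RIE) along these partitions, and the resulting lift is the It\^o lift. Intersect this event with that of Proposition~\ref{prop:semi}. Neither event depends on the equation, and (i)--(iii) follow from Theorems~\ref{thm:main} and~\ref{thm:stability} and Corollary~\ref{cor:euler}.

For the last assertion, note that the processes $Y^n$ are adapted, and hence so is $Y$. Let $X^n$ be the step approximation of $X$. Then $Y^n = \Gamma(y + \int_0^\cdot f(Y^n_{u-}) \dd X^n_u)$, and replacing $X^n$ by $X$ changes the integral by at most $\|f\|_\infty\|X - X^n\|_\infty$. By dominated convergence, the It\^o integrals of $f(Y^n_-)$ converge uniformly in probability to that of $f(Y_-)$. By \eqref{eq:lip}, $Y$ solves the It\^o equation. Again by \eqref{eq:lip}, this equation has a functional Lipschitz coefficient when written for the unconstrained process, so its solution is unique by Protter \cite[Theorem~V.7]{Protter}.
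\end{proof}

For a semimartingale, the partitions in (iii) are functions of the path alone. Under Knightian uncertainty, one function of the observed price path therefore solves the constrained equation in every semimartingale model at once, and it is stable at almost every path of each model.

\end{document}
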